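\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{col}[thm]{Corollary}
\newenvironment{remark}[1][Remarks]{\begin{trivlist}
   \item[\hskip \labelsep {\bfseries #1}]}{\end{trivlist}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\g}{\mathfrak g}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title[Roughness of stationary measures]{Roughness of stationary measures for lattice actions on the boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a semisimple Lie group that has discrete series. We prove that the stationary measure of a finitely supported random walk on an infinite discrete subgroup of $G$ never has a $C^k$ density on the Furstenberg boundary, where $k$ depends only on $G$. For irreducible lattices in $\mathrm{PSL}(2,\R)^r$ we exclude every H\"older density. We also obtain results for lattices in $\mathrm{SL}(n,\R)$. The proofs convert a regular density into a square integrable vector-valued harmonic function and then compare von Neumann dimensions.
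\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected linear semisimple Lie group, $K$ a maximal compact subgroup, and $P$ a minimal parabolic subgroup. The Furstenberg boundary $X=G/P$ carries a unique $K$-invariant probability measure $m$. Gorodnik \cite{G} proved that if $\Gamma$ is a lattice in $\mathrm{SL}(n,\R)$, then averaging any point mass on $X$ over the elements of $\Gamma$ of norm less than $T$ gives $m$ in the limit $T\to\infty$. Other groups are treated in \cite{GO}. Furstenberg \cite{F} constructed averages over lattices, with infinite support, that reproduce $m$ exactly. We ask whether a \emph{finite} average can reproduce any regular measure.

Throughout, $\mu$ is a finitely supported probability measure on $G$, and $\Gamma$ is the group generated by its support. For a vector $w$ in a representation of $G$, put $\mu w=\sum_\gamma\mu(\gamma)\gamma w$. A probability measure $\nu$ is \emph{stationary} if $\mu\nu=\nu$. When $\Gamma$ is Zariski dense, there is exactly one such measure on $X$. It is the limit distribution of every orbit under the convolution powers of $\mu$.

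If $\Gamma$ is allowed to be dense, then for each $k$ one can arrange that $\nu$ has a $C^k$ density, by the work of Bourgain \cite{Bou} and Benoist and Quint \cite{BQ1}. For discrete $\Gamma$, the conjecture of Kaimanovich and Le Prince \cite{KL} predicts that $\nu$ is singular. For nonuniform Fuchsian lattices this goes back to Guivarc'h and Le Jan \cite{GLJ}. Cocompact Fuchsian groups were settled recently by B\'enard \cite{Be} and by Kosenko and Tiozzo \cite{KT}, and many real hyperbolic lattices by Bogachev \cite{Bog}. In higher rank, the results of \cite{KZ,LTV} concern groups of infinite covolume. We know of no published result that rules out even a $C^\infty$ density for all walks on a cocompact irreducible lattice of higher rank.

Our first theorem does so, with no restriction on the real rank, the covolume or the weights.

\begin{thm}\label{th_main}
Suppose that $\operatorname{rank}G=\operatorname{rank}K$. There is $k=k(G)$ such that, whenever $\Gamma$ is infinite and discrete, no $\mu$-stationary probability measure on $X$ has a density of class $C^k$.
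\end{thm}

The hypothesis says that $G$ has discrete series. It holds for $\mathrm{Sp}(2n,\R)$, $\mathrm{SU}(p,q)$, $\mathrm{SO}(2p,q)^o$, $\mathrm{Sp}(p,q)$, the split exceptional groups other than $E_6$, and products of these. For products of hyperbolic planes we can lower the threshold to any positive exponent.

\begin{thm}\label{th_holder}
If $\Gamma$ is an irreducible lattice in $\mathrm{PSL}(2,\R)^r$, $r\ge2$, then the stationary measure on $X=(S^1)^r$ does not have a H\"older continuous density.
\end{thm}

Let $V$ be the Fr\'echet space of complex measures on $X$ with smooth density. The group $G$ acts on it by push-forward. Theorem \ref{th_main} rests on the following statement, in which $\pi^\infty$ denotes the smooth vectors of $\pi$.

\begin{thm}\label{th_map}
Let $\pi$ be an irreducible unitary representation of $G$ with $H^*(\g,K;\pi)\ne0$. There exist an irreducible finite-dimensional algebraic representation $E$ and a continuous $G$-equivariant map
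$$\Phi:V\to\pi^\infty\otimes E\quad\hbox{with}\quad\Phi(m)\neq0.$$
\end{thm}

\begin{remark}[Remarks.]
\hspace{1cm}
\begin{enumerate}
\item[1.] These theorems fall short of singularity. They do not decide whether $\nu$ can have a merely integrable density. For cocompact lattices in groups without discrete series, such as $\mathrm{SL}(n,\R)$ with $n\ge3$, we need further hypotheses (Corollary \ref{c_sln}).

\item[2.] For a nondegenerate walk on a cocompact Fuchsian group, absolute continuity makes the Na\"im and Liouville currents proportional \cite{KT}, and this forces a H\"older density. Thus the case $r=1$ of Theorem \ref{th_holder} is another form of the singularity theorem for such walks, and Theorem \ref{th_holder} extends that form to every rank.

\item[3.] In Theorem \ref{th_main}, finiteness of the support enters through a theorem of Boschheidgen and Jaikin-Zapirain \cite{BJ} on twisted $L^2$-Betti numbers, which answers a question of L\"uck \cite{Lu} for sofic groups. Reducing linear relations among translates to zero divisors on $\ell^2(\Gamma)$ is a known device for square integrable representations \cite{LPR}. Our representation $V$ is not unitary, and the tensor factor $E$ makes up for this.

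\item[4.] The proof of Theorem \ref{th_holder} borrows from \cite{KT,Bog} the idea of comparing an infinite von Neumann dimension with the finite density of lattice points along a wall. In higher rank, bounded harmonic functions are not square summable along the wall. We repair this by twisting with a branched covering of surfaces. Flat bundles appear in a different way in \cite{Be}, and dimensions of Bergman spaces in \cite{J}.
\end{enumerate}
\end{remark}

Section \ref{s_ex} gives explicit thresholds for Hermitian groups and the applications to $\mathrm{SL}(n,\R)$. Section \ref{s_ba} contains the twisting lemma and the case of nonuniform lattices. Theorem \ref{th_main} is reduced to Theorem \ref{th_map} in Section \ref{s_main}, and the latter is proved in Section \ref{s_rep}. Sections \ref{s_berg} and \ref{s_holder} are devoted to Theorem \ref{th_holder}.

\section{Examples}\label{s_ex}

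\noindent1. Let $\Omega\subset\C^N$ be a bounded symmetric domain in its Harish-Chandra realization, $G=\operatorname{Aut}(\Omega)^o$, and $A^2(\Omega)$ the Bergman space. Here the argument is explicit and applies to a smaller boundary.

\begin{thm}\label{th_bergman}
Let $\Gamma\subset G$ be infinite and discrete, and let $\nu$ be a stationary probability measure on $\bar\Omega$. Then the functional $b\mapsto\int b\,d\nu$ on holomorphic polynomials is unbounded in the norm of $A^2(\Omega)$.
\end{thm}

\begin{proof}
Suppose that it is bounded. The same bound then holds for all $b$ holomorphic near $\bar\Omega$, because their expansions in homogeneous polynomials converge uniformly on $\bar\Omega$. Identify $A^2(\Omega)$ with the space of square integrable holomorphic $N$-forms. This is a unitary representation contained in $L^2(G)$. The forms holomorphic near $\bar\Omega$ make up a dense invariant subspace.

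Let $E$ be the finite-dimensional space of holomorphic $N$-vector fields on the compact dual of $\Omega$. For $\alpha$ holomorphic near $\bar\Omega$ and $s\in E$, the contraction $\alpha(s)$ is a holomorphic function near $\bar\Omega$. Put
$$B(\alpha,s)=\int\alpha(s)\,d\nu.$$
The coefficient of $s$ is bounded on $\bar\Omega$, so $B$ extends to an element of $A^2(\Omega)^*\otimes E^*\subset L^2(G)\otimes E^*$. Since
$B(g^{-1}\alpha,g^{-1}s)=\int\alpha(s)\,d(g\nu)$, we have $\mu B=B$. Translations of $\C^N$ extend to the compact dual, so $\partial_1\wedge\dots\wedge\partial_N\in E$, and
$$B(dz_1\wedge\dots\wedge dz_N,\ \partial_1\wedge\dots\wedge\partial_N)=1.$$
This contradicts Lemma \ref{l_twist} below.
\end{proof}

\begin{col}\label{c_shilov}
Let $\Omega$ be irreducible of rank $r$ and genus $p$, and put $d=rp-N$. If $\Gamma$ is infinite and discrete, then no stationary probability measure on the Shilov boundary $S$ has a density in the Sobolev space $H^{d/2}(S)$.
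\end{col}

\begin{proof}
The irreducible $K$-spaces of polynomials are indexed by signatures $\mathbf n=(n_1,\dots,n_r)$ and are orthogonal in both $L^2(S)$ and $A^2(\Omega)$. By \cite{FK}, the ratio of the two squared norms on such a space is a quotient of generalized Pochhammer symbols,
$$(p)_{\mathbf n}/(N/r)_{\mathbf n}\ll\prod_i(1+n_i)^{p-N/r}.$$
Hence $\|b\|_{L^2(S)}^2\ll(1+j)^d\|b\|_{A^2}^2$ when $b$ is homogeneous of degree $j$. Decompose a density $\varphi\in H^{d/2}(S)$ into eigenfunctions $\varphi_j$ of the rotations $z\mapsto e^{i\theta}z$. Then $\sum(1+|j|)^d\|\varphi_j\|^2<\infty$. By the Cauchy--Schwarz inequality, the functional in Theorem \ref{th_bergman} is bounded, which is impossible.
\end{proof}

One has $d=n(n+1)/2$ for $\mathrm{Sp}(2n,\R)$, $d=n$ for $\mathrm{SO}(2,n)^o$, and $d=\min(a,b)^2$ for $\mathrm{SU}(a,b)$. Since $X$ fibres over $S$, any integer $k\ge d/2$ works in Theorem \ref{th_main} for these groups.

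\medskip
\noindent2. Let $G=\mathrm{SL}(n,\R)$ with $n\ge3$, so that $X$ is the flag variety.

\begin{col}\label{c_sln}
Let $\Gamma$ be a lattice in $\mathrm{SL}(n,\R)$, $n\ge3$.
\begin{enumerate}
\item[(i)] If $\Gamma$ is not cocompact, then $\nu$ has no continuous density.
\item[(ii)] Let $\Gamma$ be cocompact. Suppose that $\tau(\Gamma)$ is bounded for some automorphism $\tau$ of the field $\C$, and that a torsion-free subgroup $\Gamma'$ of finite index has a real cohomology class not represented by a $G$-invariant form. If the weights $\mu(\gamma)$ are rational, then $\nu$ has no $C^\infty$ density.
\end{enumerate}
\end{col}

Part (ii) covers the simple random walk on every Cayley graph of the unitary lattices over $\mathbb Z[\sqrt[4]2]$ studied in \cite{W}. Indeed, the substitution $\sqrt[4]2\mapsto i\sqrt[4]2$ makes these lattices bounded. A finite cover contains a closed flat that meets another cycle with nonzero intersection number, while invariant forms of degree $n-1$ vanish on flats because a Weyl reflection reverses their orientation.

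\begin{proof}
Part (i) is a case of Proposition \ref{p_cusp}. Suppose in (ii) that $\nu\in V$. By Matsushima's formula \cite[Ch.~VII]{BW}, $L^2(\Gamma'\backslash G)$ contains a nontrivial irreducible $\pi$ with nonzero cohomology. Take $E$ and $\Phi$ from Theorem \ref{th_map}. The $K$-fixed vector $\Phi(m)$ generates a nonzero quotient of $V$, and this quotient maps onto the trivial representation (see Section \ref{s_rep}). Since $\pi$ is irreducible and nontrivial, $E$ is nontrivial.

The average of $w=\Phi(\nu)$ over $K$ is $\Phi(m)\ne0$. So $w$ is a nonzero smooth function $\Gamma'\backslash G\to E$, and
\begin{equation}\label{e_fin}
w(x)=\sum_\gamma\mu(\gamma)\,\gamma\, w(x\gamma).
\end{equation}
By arithmeticity the commensurator of $\Gamma$ is dense in $G$. Hence $w$ is nonzero somewhere on a finite $\Gamma$-orbit $O\subset\Gamma'\backslash G$, and (\ref{e_fin}) becomes a finite linear system on $E^O$ with a nonzero solution.

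Apply $\tau$ to this system. The weights are unchanged, and $E$ is defined over $\mathbb Q$. We get a nonzero $\mu$-fixed vector for the representation in which $\gamma$ permutes $O$ and acts on $E$ through $\tau(\gamma)$. This representation is bounded, hence unitary for some inner product. By strict convexity the vector is fixed by $\Gamma$. So a subgroup of finite index in $\tau(\Gamma)$ fixes a nonzero vector of $E$. That subgroup is Zariski dense and $E$ is irreducible and nontrivial, a contradiction.
\end{proof}

\section{Basic facts}\label{s_ba}

Let $\lambda$ denote the left regular representation. We use the following case of \cite[Theorem 1.1]{BJ}.

\begin{thm}\label{th_BJ}
Let $\Gamma$ be a sofic group, $\sigma:\Gamma\to\mathrm{GL}(E)$ a finite-dimensional complex representation, and $\sum a_\gamma\gamma\in\C[\Gamma]$. Then
$$\dim_\Gamma\ker\sum a_\gamma\,\lambda(\gamma)\otimes\sigma(\gamma)=\dim E\cdot\dim_\Gamma\ker\sum a_\gamma\,\lambda(\gamma),$$
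where the operators act on $\ell^2(\Gamma)\otimes E$ and $\ell^2(\Gamma)$, and $\dim_\Gamma$ is the von Neumann dimension.
\end{thm}

The representation $\sigma$ need not be unitary or bounded.

\begin{lem}\label{l_twist}
Let $\Gamma\subset G$ be infinite and discrete, and let $E$ be a finite-dimensional representation of $G$. If $w\in L^2(G)\otimes E$ and $\mu w=w$, then $w=0$.
\end{lem}

\begin{proof}
If $u\in\ell^2(\Gamma)$ and $\mu u=u$, then strict convexity shows that $u$ is fixed by the support of $\mu$. So $u$ is constant, and $u=0$. The group $\Gamma$ is finitely generated and linear, hence residually finite and sofic. By Theorem \ref{th_BJ}, the kernel of $1-\mu$ on $\ell^2(\Gamma)\otimes E$ has dimension zero, so it is zero. Since $\Gamma$ is discrete, $L^2(G)$ is a Hilbert direct sum of copies of $\ell^2(\Gamma)$. Apply the preceding statement to each component of $w$.
\end{proof}

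As in rank one, a cusp gives a simple obstruction.

\begin{pro}\label{p_cusp}
If $G$ has no compact factors and $\Gamma$ is a nonuniform irreducible lattice, then $\nu$ has no continuous density.
\end{pro}

\begin{proof}
There is a proper parabolic subgroup $Q$ whose unipotent radical $U$ meets $\Gamma$ in a lattice. Let $p$ be a unit vector in the top exterior power of $\operatorname{Lie}U$, for a $K$-invariant norm on $\bigwedge\g$. The orbit $\Gamma p$ has finitely many points in each ball \cite[Theorem 3.4]{DM}.

If $\nu$ has a continuous density, then its image on $G/Q$ has a continuous density $\varphi$. The Jacobian of $g\in G$ at the base point of $G/Q$ is $\|gp\|^{-1}$. Therefore the function $\Psi(gp)=\varphi(gQ)/\|gp\|$ on $Gp$ satisfies
$$\Psi(v)=\sum_\gamma\mu(\gamma)\Psi(\gamma^{-1}v).$$
On $\Gamma p$ it is nonnegative and tends to zero at infinity. It does not vanish identically there, because orbits of $\Gamma$ in $G/Q$ are dense \cite[Lemma 8.5]{Mo}. The set on which it attains its maximum is thus finite, nonempty and $\Gamma$-invariant. This contradicts the Zariski density of $\Gamma$.
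\end{proof}

\section{Proof of Theorem \ref{th_main}}\label{s_main}

Since $\operatorname{rank}G=\operatorname{rank}K$, there is a discrete series representation $\pi\subset L^2(G)$ with trivial infinitesimal character. Its $(\g,K)$-cohomology is nonzero \cite[Ch.~II, \S5]{BW}. Let $E$ and $\Phi$ be given by Theorem \ref{th_map}.

As a continuous map from $V$ to the Hilbert space $L^2(G)\otimes E$, the map $\Phi$ is bounded by the $C^k$ norm for some $k$. This $k$ depends only on $G$. Smooth functions are dense in $C^k(X)$, so $\Phi$ extends equivariantly to measures with $C^k$ density.

Let $\nu$ be a stationary probability measure with such a density, and put $w=\Phi(\nu)$. Then $\mu w=w$. The average of $\nu$ over $K$ is $m$, so
$$\int_K hw\,dh=\Phi(m)\ne0.$$
Hence $w\ne0$, contrary to Lemma \ref{l_twist}.\qed

\section{Representations with cohomology}\label{s_rep}

Let $\mathcal B$ be the flag variety of $\g_\C$, let $N$ be its dimension, and let $\omega$ be its canonical bundle. The bundle $L=\omega^{-1}$ is equivariant and globally generated. For a smooth closed subvariety $Z\subset\mathcal B$ of codimension $c$, the local cohomology sheaf $\mathcal M=\mathcal H^c_Z(\mathcal O)$ is a $\mathcal D$-module. The other local cohomology sheaves vanish, so
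\begin{equation}\label{e_loc}
H^i(\mathcal B,\mathcal M\otimes\omega)=H^{i+c}_Z(\mathcal B,\omega).
\end{equation}
We need four known results.

\begin{enumerate}
\item[(a)] An irreducible unitary $\pi$ with $H^*(\g,K;\pi)\neq0$ has Harish-Chandra module $\pi_K=A_{\mathfrak q}(0)$ for a $\theta$-stable parabolic subalgebra $\mathfrak q$ \cite{VZ}. This module is $H^0(\mathcal B,\mathcal M)$, where $Z$ is the preimage of a closed $K_\C$-orbit in a partial flag variety \cite{HMSW,Ki}. For discrete series, $Z$ is a closed orbit in $\mathcal B$.

\item[(b)] For $j\ge0$ the sheaf $\mathcal M\otimes L^j$ has no higher cohomology, and the map
$H^0(\mathcal M)\otimes H^0(L^j)\to H^0(\mathcal M\otimes L^j)$ is onto. These are the vanishing theorem and the splitting lemma of Beilinson and Bernstein \cite[\S\S11.2, 11.4]{HTT}.

\item[(c)] The algebra $U(\g)^K$ acts on $K$-fixed vectors through a commutative quotient. Let $\epsilon$ be the character by which it acts on the trivial representation. The module $V_K$ of $K$-finite vectors is generated by $m$, and the annihilator of $m$ is the left ideal generated by $\operatorname{Lie}K$ and $\ker\epsilon$. This is Kostant's theorem on spherical principal series with dominant parameter \cite{Ko}, \cite[Ch.~11]{Wa}.

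\item[(d)] A homomorphism of Harish-Chandra modules extends continuously to their smooth Fr\'echet globalizations of moderate growth (Casselman and Wallach \cite[Ch.~11]{Wa}).
\end{enumerate}

It follows from (c) that every proper submodule of $V_K$ consists of measures of total mass zero. Indeed, a measure of nonzero mass averages over $K$ to a nonzero multiple of $m$. So every nonzero quotient of $V_K$ maps onto the trivial module.

\begin{lem}\label{l_sub}
For $\pi$ as in Theorem \ref{th_map}, there is an irreducible algebraic representation $E$ such that the trivial module is a subquotient of $\pi_K\otimes E$.
\end{lem}

\begin{proof}
Take $Z$ and $\mathcal M$ from (a). The variety $\mathcal B\setminus Z$ is not complete, or is empty, so its coherent cohomology vanishes in degree $N$ by Lichtenbaum's theorem \cite{Ha}. Therefore the $\g$-equivariant map
$$H^N_Z(\mathcal B,\omega)\to H^N(\mathcal B,\omega)\cong\C$$
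is onto. By (\ref{e_loc}), the trivial module is a quotient of $H^{N-c}(\mathcal B,\mathcal M\otimes\omega)$.

Put $U=H^0(L)^*$. The tautological section of $L\otimes U$ is invariant and vanishes nowhere. Its Koszul complex, tensored with $\omega$, is an exact sequence of equivariant vector bundles
$$0\to\omega\to\mathcal O\otimes U\to L\otimes\textstyle\bigwedge^2U\to L^2\otimes\bigwedge^3U\to\cdots.$$
It splits locally, so it stays exact after tensoring with $\mathcal M$. By (b) we obtain an acyclic resolution of $\mathcal M\otimes\omega$. Hence, with $j=N-c$, the module $H^j(\mathcal B,\mathcal M\otimes\omega)$ is a subquotient of $H^0(\mathcal M\otimes L^j)\otimes\bigwedge^{j+1}U$. By (b) again, this is a quotient of
$$\pi_K\otimes H^0(L^j)\otimes\textstyle\bigwedge^{j+1}U.$$
One of the irreducible summands of $H^0(L^j)\otimes\bigwedge^{j+1}U$ is the required $E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_map}]
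Let $W=\pi_K\otimes E$ be as in Lemma \ref{l_sub}. It is a Harish-Chandra module, so $W^K$ is finite-dimensional. Taking $K$-invariants is exact, and hence $\epsilon$ is a composition factor of $W^K$ under $U(\g)^K$. This algebra acts by commuting operators, so there is a nonzero $w_0\in W^K$ with eigencharacter $\epsilon$. By (c), some homomorphism $V_K\to W$ sends $m$ to $w_0$. By (d), it extends to $\Phi:V\to\pi^\infty\otimes E$.
\end{proof}

\section{A twisted Bergman space}\label{s_berg}

The disc $\D$ has the hyperbolic metric of curvature $-1$. Hyperbolic volume on its powers is written $dz$.

\begin{lem}\label{l_beta}
For every $\varepsilon>0$ there are a cocompact surface group $\Gamma_0\subset\mathrm{PSU}(1,1)$, a homomorphism $\rho:\Gamma_0\to\mathrm{PSU}(1,1)$, and a nonconstant holomorphic $\rho$-equivariant map $\beta:\D\to\D$ that is $\varepsilon$-Lipschitz. Moreover,
\begin{equation}\label{e_int}
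\int_\D(1-|z|^2)(1-|\beta(z)|^2)\,dz<\infty.
\end{equation}
\end{lem}

\begin{proof}
Take a double cover of a closed hyperbolic surface, branched over a very dense finite set. Let $\beta$ be its lift to the universal covers. By Landau's theorem, if the hyperbolic derivative of $\beta$ exceeds $\varepsilon$ at a point, then $\beta$ maps a neighbourhood of that point univalently onto a disc whose radius depends only on $\varepsilon$. This is impossible if every such disc contains a point over the branch set.

Let $J$ be the square of the hyperbolic derivative of $\beta$, and let $u=(1-|\beta|^2)^{1/2}$. For the Euclidean Laplacian,
$$-\Delta u=2\big(1-\tfrac12|\beta|^2\big)\frac{|\beta'|^2}{(1-|\beta|^2)^{3/2}}\ge\frac{uJ}{(1-|z|^2)^2}.$$
So $u$ is positive and superharmonic, and Green's formula gives $\int(1-|z|^2)uJ\,dz<\infty$. The function $J$ is $\Gamma_0$-invariant and nonzero. The function $(1-|z|^2)u$ changes by a bounded factor on each translate of a compact fundamental domain. We may therefore drop $J$ from the integral. Since $u^2\le u$, we get (\ref{e_int}).
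\end{proof}

For $w\in\D$, transport the Euclidean norm of $\C^2$ by an element of $\mathrm{SU}(1,1)$ that sends $0$ to $w$. In the resulting norm, the vector $(w,1)$ has squared length $1-|w|^2$. The norms at $w$ and $w'$ differ by a factor of at most $e^{d(w,w')/2}$.

Fix $q\ge1$ and put $E=(\C^2\otimes\C^2)^{\otimes q}$. For $z\in\D^q$, let $\|\cdot\|_z$ be the tensor product of the norms at the points $z_i$ and $\beta(z_i)$. Then
\begin{equation}\label{e_norm}
\|\cdot\|_z\le\exp\Big(\frac{1+\varepsilon}2\sum_id(z_i,z_i')\Big)\|\cdot\|_{z'}.
\end{equation}
Put $v(z)=\bigotimes_i(z_i,1)\otimes(\beta(z_i),1)$. Let $\mathcal A$ be the completion of the space of functions $F=bv$, with $b$ bounded and holomorphic on $\D^q$, in the norm
$$\|F\|^2=\int_{\D^q}\|F(z)\|_z^2\,dz.$$
By (\ref{e_int}) these norms are finite. So $\mathcal A$ is a nonzero Hilbert space of holomorphic functions. An element $\gamma\in\Gamma_0^q$ acts on $E$, up to sign, through lifts of $\gamma_i$ and $\rho(\gamma_i)$. The formula $(\gamma F)(z)=\gamma F(\gamma^{-1}z)$ defines a projective unitary action on $\mathcal A$.

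For bounded $F$, a function $\psi$ on the torus $(\partial\D)^q$, and $g\in\mathrm{PSU}(1,1)^q$, put
$$\langle F,g\psi\rangle=\int F(g\zeta)\psi(\zeta)\,d\zeta\in E,$$
where $d\zeta$ is the normalized Haar measure. The notation $g\psi$ stands for the push-forward of the measure $\psi\,d\zeta$.

\begin{lem}\label{l_pair}
Let $0<\sigma<1$ and $\varepsilon<\sigma/q$. The pairing extends to all $F\in\mathcal A$ and $\psi\in C^\sigma$, and
$$\|\langle F,g\psi\rangle\|_{g0}\ll\|\psi\|_{C^\sigma}\,\mathcal KF(g0).$$
Here $\mathcal KF$ is a nonnegative function on $\D^q$ such that $\sum_j\mathcal KF(z_j)^2\ll\|F\|^2$ for every family $(z_j)$ with a bounded number of points in each unit ball. The implied constant depends on that bound.
\end{lem}

\begin{proof}
Let $dA$ be normalized Lebesgue measure on $\D^q$, and put
$$M(z)=\int\psi(\zeta)\prod_i(1-\bar z_i\zeta_i)^{-2}\,d\zeta.$$
Each factor of the kernel has integral $1$ and $L^1$ norm $\ll(1-|z_i|)^{-1}$. Subtracting from $\psi$ its value at $\zeta_i=z_i/|z_i|$ gains a factor $(1-|z_i|)^\sigma$, for any one index $i$. Taking the geometric mean of these $q$ bounds gives
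$$|M(z)|\ll\|\psi\|_{C^\sigma}\prod_i(1-|z_i|)^{\sigma/q-1}.$$
Comparison of Taylor coefficients shows that $\int F\psi\,d\zeta=\int FM\,dA$ for bounded holomorphic $F$. Apply this to $F\circ g$ and use (\ref{e_norm}). We get the asserted bound with
$$\mathcal KF(z)=\int\prod_ie^{-(1/2+\delta)d(z_i,z_i')}\,\|F(z')\|_{z'}\,dz',\qquad\delta=\frac\sigma q-\frac\varepsilon2>0.$$
This kernel is bounded on $L^2(\D^q)$, by Schur's test with the square root of a Poisson kernel. It changes by a bounded factor when $z$ moves in a unit ball, which gives the estimate for sums.
\end{proof}

\section{Proof of Theorem \ref{th_holder}}\label{s_holder}

By Proposition \ref{p_cusp} we may assume that $\Gamma$ is cocompact. Suppose that $\nu=\varphi m$ with $\varphi\in C^{2\sigma}$, $0<\sigma<1/2$.

Put $q=r-1$. The first $q$ factors act on discs and the last on the upper half-plane, with base point $i$. Write $x=(x',x_r)$ for $x\in G$. Let $d'(x)$ be the sum of the displacements of the base points in the first $q$ factors, and let $d_r(x)$ be the displacement in the last.

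Since $\nu\ge\mu^{*n}(\gamma)\gamma\nu$ and $\varphi$ is bounded,
\begin{equation}\label{e_mass}
\mu^{*n}(\gamma)\ll e^{-d'(\gamma)-d_r(\gamma)}.
\end{equation}
Indeed, $\gamma\nu$ gives mass at least $1/2$ to a box whose volume is bounded by a constant times the right-hand side. Positivity of the Lyapunov exponent and the large deviation theorem \cite{BQ2} give $\sum\mu^{*n}(\gamma)e^{-d_r(\gamma)}\ll e^{-cn}$ for some $c>0$. Also $d'\ll n$ on the support of $\mu^{*n}$. So we can fix $\varepsilon<\sigma/q$ such that
\begin{equation}\label{e_eps}
\sum_\gamma\mu^{*n}(\gamma)e^{\varepsilon d'(\gamma)-d_r(\gamma)}\to0.
\end{equation}
Let $\Gamma_0$, $E$ and $\mathcal A$ be the corresponding objects of Section \ref{s_berg}.

Choose a subspace $\mathcal F\subset C_c((1,e))$ of finite dimension $D$. Let
$$\mathcal H\subset L^2((0,\infty),d\xi/\xi;\mathcal A)$$
be the closed span of the functions $\xi\mapsto f(e^{-j}\xi)F$, where $f\in\mathcal F$, $j\in\mathbb Z$ and $F\in\mathcal A$. The subgroup $\Lambda=\Gamma_0^q\times\{z\mapsto e^jz:j\in\mathbb Z\}$ of $G$ acts projectively and unitarily on $\mathcal H$. For $y\in\mathcal H$ and $x\in G$, put
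\begin{equation}\label{e_H}
H_y(x)=\int_0^\infty\big\langle y(\xi),\,x'\varphi(\cdot,x_r^{-1}\xi)\big\rangle\,P(x_ri,\xi)\,d\xi\in E,
\end{equation}
where $P(z,\xi)=\operatorname{Im}z/(\pi|z-\xi|^2)$. Write $|H_y(x)|$ for the norm $\|H_y(x)\|_{x'0}$. For a dense set of $y$, the expression (\ref{e_H}) is the integral of a fixed bounded function against $x\nu$. By continuity, for every $y$,
\begin{equation}\label{e_harm}
H_y(x)=\sum_s\mu(s)H_y(xs).
\end{equation}

Fix $C$ larger than $d_r$ on the support of $\mu$. Let $W$ be the set of $x\in G$ such that $x_ri$ lies within distance $C$ of the imaginary axis. Put
$$S=W\cup\{x:\operatorname{Re}x_ri<0\}.$$
We regard a point $\omega\in G/\Gamma$ as a subset of $G$. The letter $\mathbb E$ denotes integration over $G/\Gamma$ against the invariant probability measure.

\begin{lem}\label{l_sum}
Uniformly in $\omega$, we have $\sum_{x\in\omega\cap S}|H_y(x)|^2\ll\|y\|^2$.
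\end{lem}

\begin{proof}
Consider the $x\in\omega$ for which $x_ri$ lies in a unit ball with centre $z$. By discreteness, the corresponding points $x'0$ have bounded multiplicity in unit balls. Lemma \ref{l_pair} and Minkowski's inequality bound the $\ell^2$ norm of $|H_y|$ on these $x$ by a constant times $\int\|y(\xi)\|P(z,\xi)\,d\xi$.

Let $y_j$ be the restriction of $y$ to $(e^j,e^{j+1})$. On that interval, $\|y(\xi)\|\ll\|y_j\|$. Suppose that $z$ lies in the region defining $S$, at distance about $t$ from the axis, with $|z|$ about $e^l$. Then the interval has harmonic measure $\ll e^{-t-|j-l|}$. For given integers $t\ge0$ and $l$, such points are covered by $O(e^t)$ unit balls. So the sum is
$$\ll\sum_{t\ge0}e^{-t}\sum_l\Big(\sum_je^{-|j-l|}\|y_j\|\Big)^2\ll\|y\|^2.\qedhere$$
\end{proof}

\begin{lem}\label{l_count}
If $D$ is large, then for a set of $\omega$ of positive measure there is a nonzero $y\in\mathcal H$ such that $H_y=0$ on $\omega\cap W$.
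\end{lem}

\begin{proof}
Let $T_x$ be the positive operator on $\mathcal H$ with quadratic form $|H_y(x)|^2$. It has rank at most $4^q$, and $T_{\lambda x}=\lambda T_x\lambda^{-1}$ for $\lambda\in\Lambda$. By Lemma \ref{l_sum}, the operator $T=T(\omega)=\sum_{x\in\omega\cap W}T_x$ is bounded. Suppose that it is injective for almost every $\omega$. For $a>0$ and $x\in\omega\cap W$, put
$$R_x=(T+a)^{-1/2}\,T_x\,(T+a)^{-1/2}.$$
Then $0\le R_x\le1$, so $\tr R_x\le4^q$. Also $\sum_xR_x=T(T+a)^{-1}$ increases to the identity as $a\to0$.

Let $\mathcal D$ be a fundamental domain for $\Gamma_0^q$ in $\D^q$. Let $\Pi$ be the positive operator on $\mathcal H$ with quadratic form
$$\int_1^e\int_{\mathcal D}\|y(\xi)(z)\|_z^2\,dz\,\frac{d\xi}\xi.$$
Then $\sum_{\lambda\in\Lambda}\lambda\Pi\lambda^{-1}=1$ and $\tr\Pi=c_0D$, where $c_0>0$ depends only on $\mathcal A$. The group $\Lambda$ has a relatively compact fundamental domain $W_0$ in $W$, and it preserves the measure on $G/\Gamma$. Unfolding the sum over $W$ gives
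$$\mathbb E\sum_{x\in\omega\cap W}\tr(\Pi R_x)=\mathbb E\sum_{x\in\omega\cap W_0}\sum_{\lambda\in\Lambda}\tr(\lambda^{-1}\Pi\lambda R_x)\le4^q\,\mathbb E|\omega\cap W_0|.$$
As $a\to0$, the left side tends to $c_0D$. The right side is finite and independent of $D$, so $D$ is bounded.
\end{proof}

\begin{lem}\label{l_side}
If $H_y=0$ on $\omega\cap W$, then $H_y=0$ on $\omega\cap S$.
\end{lem}

\begin{proof}
A path of the walk cannot leave $S$ without visiting $W$. Start from $x\in\omega\cap S$ and iterate (\ref{e_harm}) $n$ times, stopping each path when it reaches $W$. By (\ref{e_norm}),
$$|H_y(x)|\le\sum_{\gamma:\,x\gamma\in S}\mu^{*n}(\gamma)\,e^{(1+\varepsilon)d'(\gamma)/2}\,|H_y(x\gamma)|.$$
The Cauchy--Schwarz inequality, Lemma \ref{l_sum} and (\ref{e_mass}) give
$$|H_y(x)|^2\ll\|y\|^2\sum_\gamma\mu^{*n}(\gamma)e^{\varepsilon d'(\gamma)-d_r(\gamma)}.$$
This tends to zero by (\ref{e_eps}).
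\end{proof}

\begin{lem}\label{l_read}
For almost every $\omega$, the only $y\in\mathcal H$ with $H_y=0$ on $\omega\cap S$ is $y=0$.
\end{lem}

\begin{proof}
For $\eta<0$, let $u_{\eta,t}$ be the element $z\mapsto\eta+e^{-t}z$ of the last factor. Since $\Gamma$ is irreducible, the diagonal flow in that factor is ergodic by Moore's theorem. By Fubini's theorem, almost every $\omega$ has the following property: for almost every $\eta$, each point of $G/\Gamma$ is a limit point of $u_{\eta,t}^{-1}\omega$ as $t\to+\infty$. Fix such $\omega$ and $\eta$.

Choose $p$ on the last circle such that $\psi=\varphi(\cdot,p)$ has positive integral. Choose a rotation $\kappa$ about $i$ with $\kappa p=\infty$. Given $g\in\mathrm{PSU}(1,1)^q$, there are $t_n\to\infty$ and $h_n\to(g,\kappa)$ such that $x_n=u_{\eta,t_n}h_n\in\omega$. For large $n$ we have $x_n\in S$, so $H_y(x_n)=0$.

Uniformly in $\xi>0$, we have $(x_n)_r^{-1}\xi\to p$. Since $\varphi\in C^{2\sigma}$, it follows that
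$$x_n'\varphi\big(\cdot,(x_n)_r^{-1}\xi\big)\to g\psi\quad\hbox{in }C^\sigma.$$
Also $\pi e^{t_n}P((x_n)_ri,\xi)$ tends to $(\xi-\eta)^{-2}$ and is dominated by a multiple of this function. The function $\|y(\xi)\|$ is bounded. Multiply (\ref{e_H}) by $\pi e^{t_n}$ and pass to the limit, using Lemma \ref{l_pair}. We obtain
$$\langle Y_\eta,g\psi\rangle=0,\quad\hbox{where}\quad Y_\eta=\int_0^\infty\frac{y(\xi)}{(\xi-\eta)^2}\,d\xi\in\mathcal A.$$
This holds for every $g$. Replace $g$ by $gh$ and average over the rotations $h$ of $\D^q$. By the mean value property, $Y_\eta(g0)\int\psi=0$. Hence $Y_\eta=0$ for almost every $\eta<0$.

In the variables $\log\xi$ and $\log|\eta|$, the map $y\mapsto|\eta|Y_\eta$ is convolution with $(2\cosh(t/2))^{-2}$. The Fourier transform of this kernel is $\pi s/\sinh\pi s$, which has no real zeros. Therefore $y=0$.
\end{proof}

By Lemmas \ref{l_count} and \ref{l_side}, for a set of $\omega$ of positive measure there is a nonzero $y$ such that $H_y$ vanishes on $\omega\cap S$. This contradicts Lemma \ref{l_read} and proves Theorem \ref{th_holder}.\qed

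\end{document}
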